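\documentclass{amsart}

\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Geography of Lefschetz pencils of fixed genus]{Lefschetz pencils of fixed genus between the Noether and the Bogomolov--Miyaoka--Yau lines}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that for each $g\geq 10$, every integer is the signature of a simply connected symplectic $4$-manifold with a genus $g$ Lefschetz pencil having one base point. More generally, the pairs $(\chi_h,c_1^2)$ realized by such pencils contain all lattice points of a translated cone bounded by rays of slope $2$ and $9-O(1/g)$. Hence every rational number strictly between $2$ and $9$ is the slope of a Lefschetz fibration over the sphere with a $(-1)$-section, in every sufficiently large genus. The pencils are obtained by breeding the monodromy relations of Lefschetz fibrations over a torus into a factorization of the boundary twist.
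\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Donaldson \cite{Don:99} and Gompf \cite{Go:04}, closed symplectic $4$-manifolds can be studied through Lefschetz pencils, and therefore through factorizations of boundary multitwists into right-handed Dehn twists. A basic question about this correspondence is how far the genus of a pencil restricts its total space. For a projective surface with an ample divisor $F$, the numbers $F^2$ and $K\cdot F$ leave only finitely many possibilities for the invariants
\[\chi_h=\frac{e+\sigma}{4},\qquad c_1^2=2e+3\sigma,\]
where $e$ is the Euler characteristic and $\sigma$ is the signature (cf.~\cite{KM:83}). This fails for symplectic pencils. Baykur and Van Horn-Morris \cite{BV:16} found pencils of a fixed genus with arbitrarily many critical points, and their result was extended by Dalyan, Korkmaz and Pamuk \cite{DKP:15} and by Baykur, Monden and Van Horn-Morris \cite{BMV:17}. These families grow by repeating a word of ten Dehn twists which adds $(1,2)$ to $(\chi_h,c_1^2)$. Thus they stay at a bounded distance from the Noether line $c_1^2=2\chi_h-6$, and their signatures tend to $-\infty$.

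More is known if one does not ask for base points. The \emph{slope} of a nontrivial relatively minimal genus $g$ Lefschetz fibration $X\to S^2$ is the ratio
\[\frac{c_1^2(X)+8(g-1)}{\chi_h(X)+(g-1)}.\]
\c{C}engel and Korkmaz \cite{CK:23} studied the infimum and the supremum of the slopes in a given genus, and obtained slopes arbitrarily close to $2$ for all $g\geq3$ (see also \cite{AC:26}). Baykur and Hamada \cite{BH:24} constructed Lefschetz fibrations over $S^2$ of arbitrary signature, in particular of slope greater than $8$. For fibrations, one example of positive signature yields unbounded signature in the same genus by taking fiber sums. This is of no help for pencils, because a nontrivial fiber sum has no $(-1)$-section \cite{Sm:01,St:01}. There are also simply connected symplectic $4$-manifolds approaching the Bogomolov--Miyaoka--Yau (BMY) line $c_1^2=9\chi_h$ \cite{St:98}, but Donaldson's theorem gives no uniform bound on the genus of their pencils. To our knowledge, both parts of the following problem have remained open.

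\begin{problem}\label{prob}
\begin{itemize}
\item[(a)] Is the signature of a genus $g$ Lefschetz pencil bounded from above in terms of $g$?
\item[(b)] Which part of the region between the Noether line and the BMY line is realized by Lefschetz pencils of one fixed genus?
\end{itemize}
\end{problem}

Theorem \ref{thm:first} answers (a) in the negative for all $g\geq 10$. Theorem \ref{thm:second} answers (b) asymptotically: the region that is realized opens up to the whole sector as $g\to\infty$.

\begin{theorem}\label{thm:first}
For every $g\geq 10$ and every integer $\sigma$, there are infinitely many pairwise non-homeomorphic simply connected symplectic $4$-manifolds of signature $\sigma$ which admit a genus $g$ Lefschetz pencil with one base point.
\end{theorem}

\begin{theorem}\label{thm:second}
Let $(g_0,\mu)$ be either $(10,\frac{41}{5})$ or
\[\Big(3n^2-3n+3,\ \ 9-\frac{6n+9}{2n^3-2n+3}\Big),\]
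where $n\geq 3$ is of the form $a^2+ab+b^2$ with $a,b\in\mathbb{Z}$. For every $g\geq g_0$, there exist integers $\chi_0$ and $c_0$ such that every pair of integers $(\chi,c)$ with
\begin{equation}\label{eq:cone}
2(\chi-\chi_0)\leq c-c_0\leq \mu(\chi-\chi_0)
\end{equation}
equals $(\chi_h(X),c_1^2(X))$ for a simply connected symplectic $4$-manifold $X$ admitting a genus $g$ Lefschetz pencil with one base point and only nonseparating vanishing cycles.
\end{theorem}

\begin{corollary}\label{cor}
Every rational number in the interval $(2,9)$ is, for all sufficiently large $g$, the slope of a genus $g$ Lefschetz fibration over $S^2$ with a $(-1)$-section. The supremum of the slopes of such fibrations in genus $g$ is at least $9-(9+o(1))/g$.
\end{corollary}

All of these fibrations are fiber sum indecomposable. Fibrations with a $(-1)$-section whose slope is below the holomorphic bound $4-4/g$ were constructed earlier by Hamada, Kobayashi and Monden \cite{HKM:19}.

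\begin{remark}
By \cite{Go:04}, the manifolds in Theorem \ref{thm:second} carry integral symplectic forms $\omega$ Poincar\'e dual to the fiber. So for a given $g$ they all have the same numbers $[\omega]^2=1$ and $K\cdot[\omega]=2g-3$.
\end{remark}

\begin{remark}
We do not decide Problem \ref{prob}(a) for $3\leq g\leq 9$. Our results are existence statements only, and they say nothing on whether slopes outside $(2,9)$ occur for $g\geq 3$.
\end{remark}

The proofs use the breeding technique, in which relations supported on subsurfaces are combined so that their boundary twists cancel (cf.~\cite{KO:08,Bay:15,BH:24}). Our building blocks are Lefschetz fibrations over a \emph{torus}. In section~\ref{sec:blocks} we obtain them from the configuration of elliptic curves used by Hirzebruch in \cite{Hir:84}. In section~\ref{sec:construction} we breed arbitrarily many copies of one block into a pencil whose genus exceeds that of the block by two. Two ideas there come from earlier work. Absorbing a commutator by conjugating a subword goes back to \cite{BV:16,DKP:15}, building on \cite{BKM:13}. Collecting a high power of a bounding pair and then substituting for it is the method of \cite{CK:23}.

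\section{Preliminaries}

\subsection{Lefschetz pencils and positive factorizations}\label{subsec:LP}
We write $\Gamma(R)$ for the mapping class group of a compact oriented surface $R$, with the boundary fixed pointwise, and $\Gamma_g^b$ when $R=\Sigma_g^b$ has genus $g$ and $b$ boundary components. The right-handed Dehn twist about $c$ is $t_c$. Products act from right to left, and $[x,y]=xyx^{-1}y^{-1}$. A curve $c\subset R$ is nonseparating if $R\setminus c$ is connected. It then remains nonseparating in any connected surface containing $R$.

In this paper a \emph{positive word} is a word in right-handed Dehn twists about nonseparating curves, and $|W|$ is its length. For a mapping class $f$, the word $f(W)$ is obtained by replacing each letter $t_c$ with $t_{f(c)}$; it represents $fWf^{-1}$. By a \emph{subword} we mean a subsequence of letters, not necessarily consecutive. If $A$ is a subword of $W$, then the Hurwitz moves $t_at_b\sim t_bt_{t_b^{-1}(a)}$ transform $W$ into $AA'$ for some positive word $A'$.

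The following facts can be found in \cite{GS:99,BKM:13}. A positive word $W$ representing the boundary twist $t_\delta\in\Gamma_g^1$ determines a genus $g$ Lefschetz pencil with one base point on a symplectic $4$-manifold $X_W$. The group $\pi_1(X_W)$ is the quotient of $\pi_1(\Sigma_g)$ by the normal closure of the curves in $W$. Blowing up the base point gives a Lefschetz fibration over $S^2$ with a $(-1)$-section. Similarly, a genus $h$ Lefschetz fibration over the torus, with nonseparating vanishing cycles and two disjoint sections of self-intersection $-\psi$, gives a relation
\begin{equation}\label{eq:torus}
U\,[x,y]=(t_{\delta_1}t_{\delta_2})^{\psi}\quad\text{in }\Gamma_h^2,
\end{equation}
where $U$ is a positive word with one letter for each critical point.

We will use chain relations in the following form (cf.~\cite{FM:12}). Let $c_1,c_2,\dots$ be a chain of curves, put $t_i=t_{c_i}$, and let
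\[J_k=t_kt_{k-1}\cdots t_1\,t_1\cdots t_{k-1}t_k .\]
The braid relations imply that $J_k$ commutes with $t_1,\dots,t_{k-1}$, so that the $J_k$ commute with each other, and that $J_1J_2\cdots J_k=(t_1\cdots t_k)^{k+1}$. For odd $k$, this element is the product of the twists about the two boundary curves of a regular neighborhood of $c_1\cup\dots\cup c_k$. For even $k$, it acts on the curves in this neighborhood as the hyperelliptic involution, and its square is the boundary twist.

\subsection{The degree of a relation}\label{subsec:degree}
Let $F$ be a closed surface of positive genus, $H=H_1(F;\mathbb{R})$, and let $\wt{\Sp}(H)$ be the universal cover of the symplectic group. For a curve $c\subset F$, the path
\[s\longmapsto I+s\big((t_c)_*-I\big),\qquad 0\leq s\leq 1,\]
lies in $\Sp(H)$ and defines a lift of $(t_c)_*$ to $\wt{\Sp}(H)$. We denote by $\tau$ the generator of $\pi_1(\Sp(H))\cong\mathbb{Z}$ obtained by lifting $(t_at_b)^6$, where $a$ and $b$ meet once.

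\begin{definition}
If a word $\varrho$ in Dehn twists and their inverses is trivial in $\Gamma(F)$, then the product of the lifts of its letters is $\tau^{\lambda(\varrho)}$ for an integer $\lambda(\varrho)$, which we call the \emph{degree} of $\varrho$. If $F$ is a sphere, we set $\lambda(\varrho)=0$.
\end{definition}

For the monodromy relation of a Lefschetz fibration, the degree is the first Chern number of the Hodge bundle, and it determines the signature.

\begin{theorem}[{\cite{Mey:73,Sm:99}, cf.~\cite{EN:05}}]\label{thm:sign}
Let $X$ be a Lefschetz fibration over a closed surface with $\nu$ critical points, nonseparating vanishing cycles, and monodromy relation $\varrho=1$. Then $\sigma(X)=4\lambda(\varrho)-\nu$.
\end{theorem}

This is Meyer's formula for $\nu=0$, and Smith's formula when the base is $S^2$. The general case follows from these two. Take copies of $X$ and copies of a fibration over $S^2$ with the same total number of nonseparating singular fibers. Remove neighborhoods of these fibers, reverse the base orientation in the second collection, and glue. The result is a surface bundle whose signature and degree are the differences of those of the two collections.

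\begin{lemma}\label{lem:subsurface}
Let $R\subset F$ be a connected subsurface, and let $\widehat{R}$ be the closed surface obtained by capping $R$ with disks. If a word in twists about curves in $R$ is trivial in $\Gamma(R)$, then its degrees in $F$ and in $\widehat{R}$ are equal.
\end{lemma}

\begin{proof}
Let $V\subset H$ be the image of $H_1(R;\mathbb{R})$ and $V_0=V\cap V^{\perp}$, so that $V/V_0\cong H_1(\widehat{R};\mathbb{R})$. The loop defined by the word lies in the group
\[G=\{M\in\Sp(H)\mid (M-I)H\subset V\},\]
whose elements fix $V^\perp$ pointwise. Its image under $G\to\Sp(V/V_0)$ is the corresponding loop for $\widehat{R}$. The kernel of this map is a unipotent algebraic group, hence contractible. A complement $V'$ of $V_0$ in $V$ gives a splitting $\Sp(V')\subset G$, which is therefore a homotopy equivalence. If $V'=0$, both degrees vanish. Otherwise the inclusion $\Sp(V')\subset\Sp(H)$ identifies the two generators $\tau$.
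\end{proof}

Now let $F$ be obtained by capping $\Sigma_g^1$, and let $\wt{\Gamma}$ be the central extension of $\Gamma_g^1$ by $\langle\tau\rangle$ pulled back from $\wt{\Sp}(H)$. Each twist has a preferred lift $\tilde{t}_c\in\wt{\Gamma}$, so each word $W$ has a lift $\wt{W}$. For any lift $\tilde{f}$ of $f\in\Gamma_g^1$, we have
\begin{equation}\label{eq:conj}
\tilde{f}\,\tilde{t}_c\,\tilde{f}^{-1}=\tilde{t}_{f(c)}.
\end{equation}
Consequently the braid relations hold in $\wt{\Gamma}$, and Hurwitz moves do not change $\wt{W}$. By Lemma \ref{lem:subsurface}, the lantern relation also holds in $\wt{\Gamma}$. The same lemma gives
\begin{equation}\label{eq:threechain}
(\tilde{t}_1\tilde{t}_2\tilde{t}_3)^4=\tau\,\tilde{t}_u\tilde{t}_v,
\end{equation}
where $u$ and $v$ are the boundary curves of a neighborhood of $c_1\cup c_2\cup c_3$, since after capping the left-hand side becomes $(t_1t_2t_1)^4=(t_1t_2)^6$.

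If a positive word $W$ represents $t_\delta\in\Gamma_g^1$, then $\wt{W}=\tau^{\lambda(W)}\tilde{t}_\delta$. We have $e(X_W)=3-4g+|W|$, and $\sigma(X_W)=4\lambda(W)-|W|+1$ by Theorem \ref{thm:sign}. Therefore
\begin{equation}\label{eq:invariants}
\chi_h(X_W)=\lambda(W)+1-g,\qquad c_1^2(X_W)=12\lambda(W)-|W|+9-8g.
\end{equation}

\section{Lefschetz fibrations over a torus near the BMY line}\label{sec:blocks}

The surfaces in this section are cyclic variants of the branched covers in \cite{Hir:84}. What matters for us is that they fiber over a torus with only nodal singularities, and that they have sections whose self-intersection is small compared with $\chi_h$.

\begin{lemma}\label{lem:blocks}
For each row of the following table, there is a genus $h$ Lefschetz fibration $S\to T^2$ with nonseparating vanishing cycles, two disjoint sections of self-intersection $-\psi$, and the listed invariants. In row {\rm(i)}, $n\geq 3$ is any integer of the form $a^2+ab+b^2$.
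\[
\begin{array}{c|ccccc}
 & h & \psi & e(S) & c_1^2(S) & \chi_h(S)\\ \hline
{\rm(i)} & 3n^2-3n+1 & 1 & n^3 & 3n^3-4n & (n^3-n)/3\\
{\rm(ii)} & 8 & 4 & 64 & 152 & 18
\end{array}
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\zeta=e^{\pi i/3}$, $E=\mathbb{C}/\mathbb{Z}[\zeta]$, and $A=E\times E$ with coordinates $(z,w)$. Let $T_1,\dots,T_4\subset A$ be the kernels of the homomorphisms
\[w,\qquad w-z,\qquad w-\zeta z,\qquad (2-\zeta)w-z .\]
The six $2\times2$ determinants of these linear forms are $1,\zeta,1,\zeta^2,\zeta^2,-\zeta$, which are all units. Hence the $T_i$ are elliptic curves, and any two of them meet transversely at the origin and nowhere else. Each $T_i$ is transverse to the fibers $\{z\}\times E$ and meets each of them in $r_i$ points, where $(r_1,r_2,r_3,r_4)=(1,1,1,3)$ because $|2-\zeta|^2=3$.

We choose $\alpha,\beta\in\mathbb{Z}[\zeta]$, an integer $N$, and weights $a_i$ as follows:
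\begin{itemize}
\item[(i)] $\alpha=\beta$ with $|\alpha|^2=n$, \ $N=n$, \ $(a_1,\dots,a_4)=(1,n-1,1,n-1)$;
\item[(ii)] $\alpha=4$, $\beta=1$, \ $N=4$, \ $(a_1,\dots,a_4)=(1,3,2,2)$.
\end{itemize}
Let $\rho(z,w)=(\alpha z,\beta w)$, an isogeny of degree $d=|\alpha\beta|^2$. The class $\rho^*(\sum a_i[T_i])$ is divisible by $N$ in $H^2(A;\mathbb{Z})$. In case (i), this is because $\rho^{-1}(T_i)$ consists of $n$ translates of $T_i$. In case (ii), $\rho^*$ multiplies the three K\"unneth components of a class by $16$, $4$ and $1$, and the last component is the degree on a fiber, namely $\sum a_ir_i=12$.

\textbf{Step 2.} Let $Y$ be the blow-up of $A$ at the $d$ points of $\ker\rho$, let $\mathcal{E}$ be the sum of the exceptional curves, and let $D_i$ be the proper transform of $\rho^{-1}(T_i)$. The $D_i$ are pairwise disjoint, each is a disjoint union of elliptic curves, and
\[K_Y=\mathcal{E},\qquad \mathcal{E}^2=-d,\qquad D_i\cdot\mathcal{E}=d,\qquad D_i^2=-d,\qquad e(Y)=d.\]
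Since $N$ divides $\sum a_i$, Step 1 shows that $\sum a_iD_i$ is divisible by $N$ in $H^2(Y;\mathbb{Z})$. It is then divisible by $N$ in $\operatorname{Pic}(Y)$, by the Lefschetz $(1,1)$ theorem and the divisibility of $\operatorname{Pic}^0(Y)$. Let $\pi:S\to Y$ be the normalization of the associated $N$-fold cyclic cover (cf.~\cite[\S3]{EV:92}). The branch locus is smooth, so $S$ is smooth. The ramification index along $D_i$ is $m_i=N/\gcd(N,a_i)\geq2$, and $m_1=m_2=N$. As all branch curves are tori and $K_S$ is numerically equivalent to $\pi^*\big(\mathcal{E}+\sum(1-\frac{1}{m_i})D_i\big)$, we get
\[e(S)=Nd,\qquad c_1^2(S)=Nd\Big(3-\sum_{i=1}^4\frac{1}{m_i^2}\Big).\]
These formulas give the last three columns of the table.

\textbf{Step 3.} Let $p:Y\to E$ be induced by the coordinate $z$. Its critical points are the $d$ nodes at which an exceptional curve meets the proper transform of a fiber. The restriction of $p$ to each $D_i$ is unramified. Hence the nodes avoid the branch locus, and near a point of $D_i$ there are coordinates $(p,q)$ with $D_i=\{q=0\}$. It follows that $p\circ\pi:S\to E$ is a submersion except at the $Nd$ preimages of the nodes, which are nondegenerate critical points. A regular fiber is connected because $\pi$ is totally ramified along $D_1$. Its genus $h$ satisfies
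\[2h-2=N|\beta|^2\sum_{i=1}^4 r_i\Big(1-\frac{1}{m_i}\Big),\]
which is $6n(n-1)$ in case (i) and $14$ in case (ii).

A singular fiber of $p$ consists of a torus and $|\beta|^2$ exceptional curves. Each exceptional curve meets $D_1$, so its preimage is connected. The torus meets $D_4$ in $3|\beta|^2-|\beta|^2>0$ points, so every component of its preimage has degree at least $2$ over it. Such a component therefore meets the preimage of each exceptional curve of that fiber in at least two nodes. Thus no node disconnects its fiber, that is, all vanishing cycles are nonseparating.

Finally, the graphs $\{w=0\}$ and $\{w=(\alpha/\beta)z\}$ each contain $|\alpha|^2$ points of $\ker\rho$. Their proper transforms are components of $D_1$ and $D_2$, and they are disjoint sections of $p$ of self-intersection $-|\alpha|^2$. Since $\pi$ is totally ramified along them, they lift to disjoint sections of $p\circ\pi$ of self-intersection $-|\alpha|^2/N=-\psi$. A small perturbation near the critical points makes the critical values distinct.
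\end{proof}

\section{Topological construction of Lefschetz pencils of fixed genus}\label{sec:construction}

Throughout this section we fix $h\geq 3$ and $g\geq h+2$. Let $c_1,\dots,c_{2g}$ be a chain whose regular neighborhood is $\Sigma_g^1$. We consider the subsurfaces
\[R\cong\Sigma_h^2\ \subset\ R'\cong\Sigma_{h+1}^2\ \subset\ \Sigma_g^1,\]
which are regular neighborhoods of $c_1\cup\dots\cup c_{2h+1}$ and $c_1\cup\dots\cup c_{2h+3}$, respectively. Let $\delta_1,\delta_2$ be the boundary curves of $R$, and put $\Delta=t_{\delta_1}t_{\delta_2}$. Each $\delta_i$ meets $c_{2h+2}$ once, so it is nonseparating in $R'$. The chain relation gives
\begin{equation}\label{eq:start}
t_\delta=C\cdot C\cdot Z,\qquad C=J_1\cdots J_{2h+3},\quad Z=(J_{2h+4}\cdots J_{2g})^2 .
\end{equation}
The word $C$ represents the boundary multitwist of $R'$, and $Z$ contains each of $t_1,\dots,t_{2g}$ as a letter.

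\subsection{Factorizations containing high powers of a Dehn twist}
The next lemma is a form of the construction in \cite{BV:16,DKP:15}. We give the proof because we need to know the degree and the number of repeated twists.

\begin{lemma}\label{lem:power}
For every nonseparating curve $c\subset R'$ and every $m\geq 1$, there is a positive word $F_m(c)$ containing $t_c^{4m}$ as a subword, such that
\[\wt{F_m(c)}=\tau^{m-1}\wt{C},\qquad |F_m(c)|=|C|+10(m-1).\]
\end{lemma}

\begin{proof}
There is $f\in\Gamma(R')$ with $f(c_1)=c$. Up to a power of $\tau$, the element $\wt{C}$ is the product of the lifts of the two boundary twists of $R'$, so it commutes with $\tilde{f}$ by \eqref{eq:conj}. Hence it suffices to treat $c=c_1$.

Let $u$ and $v$ be as in \eqref{eq:threechain}. Each of them meets $c_4$ once and is disjoint from $c_3$. Since the $J_k$ commute and $J_1J_2J_3=(t_1t_2t_3)^4$, the positive word
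\[C'=J_4\,J_5\,(t_ut_v)\,J_6\cdots J_{2h+3}\]
has lift $\tau^{-1}\wt{C}$ and length $|C|-10$. Taking $t_4$ from $J_5$ and $t_3t_4$ from $J_6$, we see that $C'$ contains the subword
\[\phi=J_4\cdot t_4t_ut_3t_4 .\]
So $C'$ is Hurwitz equivalent to $\phi B$ for a positive word $B$.

Recall that $t_at_b(a)=b$ whenever $a$ and $b$ meet once. It follows that $t_4t_ut_3t_4$ exchanges $u$ and $c_3$. The element $J_4$ fixes $c_3$. It also sends $u$ to $v$, because $t_ut_vJ_4=J_1J_2J_3J_4$ acts as the hyperelliptic involution of a neighborhood of $c_1\cup\dots\cup c_4$, which exchanges $u$ and $v$. Therefore
\[\phi(u)=c_3,\qquad \phi(c_3)=v .\]
Put $\xi=t_ut_3^{-1}$. By \eqref{eq:conj} we have $\tilde{\phi}\,\tilde{\xi}^{m}\,\tilde{\phi}^{-1}=\tilde{t}_3^{\,m}\tilde{t}_v^{\,-m}$. Since $u$, $v$ and $c_3$ are disjoint, this yields
\begin{equation}\label{eq:selfsimilar}
(\tilde{t}_u\tilde{t}_v\tilde{t}_3^{\,-2})^m\cdot\tilde{\xi}^{-m}\tilde{\phi}\,\tilde{\xi}^{m}=\tilde{\phi}.
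\end{equation}

The word $(t_1t_2t_3)^4$ contains the subword $t_1t_3t_1t_3t_1t_1$, and $t_1$ commutes with $t_3$. So it is Hurwitz equivalent to $t_3^2\,T$, where $T$ is a positive word of length $10$ beginning with $t_1^4$. By \eqref{eq:threechain}, we have $\wt{T}=\tau\,\tilde{t}_u\tilde{t}_v\tilde{t}_3^{\,-2}$. Now \eqref{eq:selfsimilar} shows that
\[F_m(c_1)=T^m\cdot\xi^{-m}(\phi)\cdot B\]
has lift $\tau^m\wt{C'}=\tau^{m-1}\wt{C}$. It has the required length and contains $t_1^{4m}$.
\end{proof}

\subsection{Breeding a Lefschetz fibration over a torus}\label{subsec:breeding}
We now construct positive factorizations of powers of $\Delta$ inside $R$. Note that $\wt{\Delta}$ commutes with every lift of every element of $\Gamma(R)$, by \eqref{eq:conj}. Moreover, conjugating the chain relation $\Delta=(t_1\cdots t_{2h+1})^{2h+2}$ in $\Gamma(R)$ shows the following:
\begin{itemize}
\item[$(*)$] for any nonseparating curve $c\subset R$, the element $\Delta$ is represented by a positive word in $\Gamma(R)$ beginning with $t_c$.
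\end{itemize}

The point of the next lemma is that any number of copies of a relation over the torus can be used at the cost of only two auxiliary words, whose lengths do not depend on that number.

\begin{lemma}\label{lem:breeding}
Let $S\to T^2$ be a genus $h$ Lefschetz fibration with nonseparating vanishing cycles and two disjoint sections of self-intersection $-\psi\leq0$. Then there are integers $k\geq 1$, $\lambda_0$ and $\ell_0$ such that for every $j\geq 0$ there is a positive word $G_j$ with
\[\wt{G_j}=\tau^{\,j\chi_h(S)+\lambda_0}\,\wt{\Delta}^{\,j\psi+4k},\qquad |G_j|=j\,e(S)+\ell_0 .\]
\end{lemma}

\begin{proof}
Consider the relation \eqref{eq:torus} in $\Gamma(R)$. Since the base is a torus, $|U|=e(S)$. By Theorem \ref{thm:sign}, the degree of the relation in $\widehat{R}$ is $(\sigma(S)+e(S))/4=\chi_h(S)$. Choose lifts $\tilde{x},\tilde{y}\in\wt{\Gamma}$ of $x$ and $y$. Lemma \ref{lem:subsurface} gives
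\[\wt{U}\,\tilde{x}=\tau^{\chi_h(S)}\,\wt{\Delta}^{\psi}\;\tilde{y}\,\tilde{x}\,\tilde{y}^{-1}.\]
We raise both sides to the $j$-th power and multiply by $\tilde{x}^{-j}$ on the right. This shows that the positive word $U_j=U\cdot x(U)\cdots x^{j-1}(U)$ satisfies
\begin{equation}\label{eq:cover}
\wt{U_j}=\tau^{\,j\chi_h(S)}\,\wt{\Delta}^{\,j\psi}\;\tilde{y}\,\tilde{x}^{j}\,\tilde{y}^{-1}\tilde{x}^{-j}.
\end{equation}

The group $\Gamma(R)$ is generated by twists about nonseparating curves, since $h\geq2$. By $(*)$, each $t_c^{-1}\Delta$ is represented by a positive word. Hence for some $k\geq1$ there are positive words $P$ and $Q$ representing $y\Delta^{2k}$ and $y^{-1}\Delta^{2k}$. Write $\wt{P}=\tau^{\lambda_1}\tilde{y}\,\wt{\Delta}^{2k}$ and $\wt{Q}=\tau^{\lambda_2}\tilde{y}^{-1}\wt{\Delta}^{2k}$, and set
\[G_j=Q\cdot U_j\cdot x^j(P).\]
Since $\tilde{y}^{-1}\cdot(\tilde{y}\tilde{x}^{j}\tilde{y}^{-1}\tilde{x}^{-j})\cdot(\tilde{x}^{j}\tilde{y}\tilde{x}^{-j})=1$, equation \eqref{eq:cover} gives the claim with $\lambda_0=\lambda_1+\lambda_2$ and $\ell_0=|P|+|Q|$.
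\end{proof}

To reach every lattice point, we also need a way to change the length by one.

\begin{lemma}\label{lem:lantern}
There are positive words $L_0$ and $L_1$ representing $\Delta^4$ such that $\wt{L_0}=\wt{L_1}$ and $|L_1|=|L_0|-1$.
\end{lemma}

\begin{proof}
Since $h\geq3$, the interior of $R$ contains a four-holed sphere with connected complement. All seven curves of its lantern relation $t_{b_1}t_{b_2}t_{b_3}t_{b_4}=t_{b_5}t_{b_6}t_{b_7}$ are nonseparating. Applying $(*)$ to $b_1,\dots,b_4$ and then performing Hurwitz moves, we represent $\Delta^4$ by a positive word $L_0=t_{b_1}t_{b_2}t_{b_3}t_{b_4}L$. Put $L_1=t_{b_5}t_{b_6}t_{b_7}L$. The lifts agree because the lantern relation holds in $\wt{\Gamma}$.
\end{proof}

\subsection{Construction of the pencils}

\begin{proof}[Proof of Theorem \ref{thm:second}]
Take $S$, $h$ and $\psi$ from Lemma \ref{lem:blocks}, using row (ii) if $g_0=10$ and row (i) otherwise. In both cases $g_0=h+2$. Put
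\[p=4\chi_h(S)+2\psi,\qquad q=4c_1^2(S)+12\psi,\qquad r=q-2p .\]
The table gives
\[\frac{q}{p}=\frac{656}{80}=\frac{41}{5}\ \text{ in case (ii)},\qquad \frac{q}{p}=\frac{18n^3-24n+18}{2n^3-2n+3}\ \text{ in case (i)}.\]
Thus $q/p=\mu>2$, and $r>0$. Fix $g\geq h+2$, and let $k$ be as in Lemma \ref{lem:breeding}.

\textbf{Step 1.} We construct a pencil for each triple of integers $i\geq0$, $l\geq 0$ and $0\leq s<r$. Put $m=i\psi+k+r$. By \eqref{eq:start} and Lemma \ref{lem:power}, the positive word
\[F_m(\delta_1)\cdot F_{m+l}(\delta_2)\cdot Z\]
represents $t_\delta$. Its first two factors contain the subword $t_{\delta_1}^{4m}t_{\delta_2}^{4m}$. After Hurwitz moves within these two factors, the word becomes
\[\Delta^{4m}\cdot B\cdot Z=\Delta^{4i\psi+4k}\cdot(\Delta^4)^r\cdot B\cdot Z\]
for some positive word $B$. Substituting the words of Lemmas \ref{lem:breeding} and \ref{lem:lantern}, we obtain a positive factorization of $t_\delta$,
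\[W=G_{4i}\cdot L_1^{\,s}L_0^{\,r-s}\cdot B\cdot Z .\]
It defines a genus $g$ Lefschetz pencil on $X_W$ with one base point and nonseparating vanishing cycles. The factor $Z$ contains the twists about $c_1,\dots,c_{2g}$, and these curves normally generate $\pi_1(\Sigma_g)$. Hence $X_W$ is simply connected.

\textbf{Step 2.} We compute $\lambda(W)$ and $|W|$ up to additive constants independent of $i$, $l$ and $s$.
\begin{itemize}
\item The words $F_m(\delta_1)$ and $F_{m+l}(\delta_2)$ contribute $2i\psi+l$ to the degree and $20i\psi+10l$ to the length.
\item Substituting $G_{4i}$ for $\Delta^{4i\psi+4k}$ adds $4i\chi_h(S)$ to the degree and $4i\,e(S)-8i\psi$ to the length.
\item Substituting $L_1^sL_0^{r-s}$ for $\Delta^{4r}$ adds $0$ to the degree and $-s$ to the length.
\end{itemize}
Therefore
\[\lambda(W)=\mathrm{const}+ip+l,\qquad |W|=\mathrm{const}+i\big(4e(S)+12\psi\big)+10l-s .\]
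Since $12\chi_h(S)-e(S)=c_1^2(S)$, we have $12p-(4e(S)+12\psi)=q$. By \eqref{eq:invariants}, there are integers $\chi_0$ and $c_0$, independent of $i$, $l$ and $s$, such that
\begin{equation}\label{eq:final}
\big(\chi_h(X_W),\,c_1^2(X_W)\big)=(\chi_0,c_0)+i\,(p,q)+l\,(1,2)+s\,(0,1).
\end{equation}

\textbf{Step 3.} Suppose that $(\chi,c)$ satisfies \eqref{eq:cone}. By the first inequality, we can write
\[(c-c_0)-2(\chi-\chi_0)=ir+s\qquad\text{with } i\geq 0 \text{ and } 0\leq s<r .\]
The second inequality gives $ir\leq(\mu-2)(\chi-\chi_0)=\frac{r}{p}(\chi-\chi_0)$. So the integer $l=\chi-\chi_0-ip$ is nonnegative. For these values of $i$, $l$ and $s$, the right-hand side of \eqref{eq:final} is $(\chi,c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
We apply Theorem \ref{thm:second} with $(g_0,\mu)=(10,\frac{41}{5})$. As $2<8<\mu$, the point $(\chi,8\chi+\sigma)$ satisfies \eqref{eq:cone} for all sufficiently large $\chi$. The corresponding manifolds have signature $c_1^2-8\chi_h=\sigma$ and pairwise distinct Euler characteristics.
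\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Blow up the base point of a pencil in Theorem \ref{thm:second} with invariants $(\chi,c)$. The result is a relatively minimal Lefschetz fibration with a $(-1)$-section and slope $(c+8g-9)/(\chi+g-1)$. The pairs $(\chi+g-1,\,c+8g-9)$ run over all lattice points of a translate of the cone spanned by $(1,2)$ and $(1,\mu)$. Every ray from the origin with rational slope in $(2,\mu)$ eventually stays in this cone, so every such slope occurs for each $g\geq g_0$.

For large $g$, let $n$ be the largest perfect square with $3n^2-3n+3\leq g$. Then $n^2=(1+o(1))\,g/3$, and
\[9-\mu=\frac{6n+9}{2n^3-2n+3}=\frac{9+o(1)}{g},\]
which proves both statements.
\end{proof}

\end{document}
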